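\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{mainresult}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\D}{\mathsf{D}}
\newcommand{\Db}{\mathsf{D}^{\mathsf{b}}}
\newcommand{\Dm}{\mathsf{D}^{-}}
\newcommand{\kos}{/\!\!/}
\newcommand{\lot}{\otimes^{\mathbf{L}}}
\newcommand{\ida}{\mathfrak{a}}
\newcommand{\idb}{\mathfrak{b}}
\newcommand{\idc}{\mathfrak{c}}
\newcommand{\idm}{\mathfrak{m}}
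\newcommand{\idn}{\mathfrak{n}}
\newcommand{\idp}{\mathfrak{p}}
\newcommand{\idq}{\mathfrak{q}}
\newcommand{\idr}{\mathfrak{r}}
\newcommand{\idt}{\mathfrak{t}}
\newcommand{\idP}{\mathfrak{P}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\ecodim}{ecodim}
\DeclareMathOperator{\gtime}{gt}

\title[Strong generators, completion and quasi-excellence]{Strong generators, completion and quasi-excellence for bounded derived categories of Noetherian rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the commutative Noetherian local rings $R$ whose bounded derived category has a strong generator. They are exactly those for which the embedding codimension of the completion $\widehat R$ at each prime equals that of $R$ at the prime below it. We also prove a converse to Aoki's theorem that quasi-excellence implies strong generation: a separated Noetherian scheme is quasi-excellent of finite dimension if and only if every integral scheme finite over it has a strongly generated bounded derived category. Over $\mathbb{Q}$, it suffices to test integral closed subschemes. Both results rest on the fact that completing a local ring does not change the generation time of a complex.
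\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Bondal and Van den Bergh \cite{BV03} called an object of a triangulated category a strong generator if every object can be built from it using finite sums, shifts, summands and a bounded number of cones. They deduced a representability theorem from its existence, and Rouquier \cite{Rou08} turned the best possible bound into a notion of dimension. It has since been a basic problem to decide which categories of algebraic geometry have a strong generator. For perfect complexes on a separated Noetherian scheme the answer is known: the scheme has to be regular of finite dimension \cite[Theorem~0.5]{Nee21}. For the bounded derived category of coherent sheaves there is a long line of sufficient conditions, but to our knowledge no ring-theoretic characterization, even over local rings.

\subsection{Strong generation of bounded derived categories}

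We write $\Db(R)$ for the bounded derived category of finitely generated modules over a commutative Noetherian ring $R$, and $\Db(\coh X)$ for its analogue on a scheme. A strong generator is known to exist in the following cases.

\begin{enumerate}[label=(\arabic*)]
\item Smooth varieties \cite{BV03}, and then all separated schemes of finite type over a perfect field \cite{Rou08}.
\item Complete local rings with a perfect coefficient field \cite{AT15}, and then equicharacteristic excellent local rings and algebras essentially of finite type over a field \cite{IT16}.
\item Separated schemes essentially of finite type over a separated excellent scheme of dimension at most two, by Neeman \cite{Nee21}, who used de Jong's alterations.
\item All separated Noetherian quasi-excellent schemes of finite dimension, by Aoki \cite{Aok21}, who used Gabber's local uniformization. This contains the previous cases.
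\item Regular rings of finite dimension, whether quasi-excellent or not.
\end{enumerate}

\subsection{Problems about strong generators}

Two questions arise from this list. Aoki's theorem provides strong generators on all schemes finite over a given one. Is quasi-excellence necessary for this conclusion, or is it only needed for local uniformization? For a single ring it is not necessary, as (5) shows. Which common feature of regular and of quasi-excellent rings is then responsible for strong generation?

The closest earlier results are the following. Iyengar and Takahashi \cite{IT19} proved that all the categories $\Db(R/\idp)$, $\idp\in\Spec R$, have a generator, not necessarily a strong one, if and only if all the $R/\idp$ have open regular locus. This accounts for one half of the definition of quasi-excellence and says nothing about formal fibres. Dey, Lank and Takahashi \cite{DLT25} characterized strong generation of all the $\Db(R/\idp)$ by another homological condition, the non-vanishing of cohomology annihilators. For isolated singularities, a link between bounded generation and the completion appears in \cite{DT15,BHST16}. We answer the first question in general, and the second one for all local rings.

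\subsection{The completion result}

Our method comes from the work of Maillard and Šťovíček \cite[\S\S3.5 and~5.1]{MS25}, who showed that strong generation passes from a Noetherian tensor-triangulated category to its completion. Their idea is that the Koszul objects of a complete object already live in the category one started with, so a strong generator builds all of them in the same number of steps. A ghost argument then transfers the bound to the complete object.

Their theorem does not apply to $\Db(R)$ for singular $R$. This category is not closed under the derived tensor product, and its graded Hom-modules are not finitely generated over $R$. We show that the idea survives if one works with the coghost towers of Oppermann and Šťovíček \cite{OS12}, and that the bound is then transferred without any loss. Let $\gtime(G)$ denote the generation time of $G$, so that $G$ is a strong generator precisely when $\gtime(G)<\infty$.

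\begin{mainresult}[see Theorem~\ref{thm:completion} and Corollary~\ref{cor:adic}]\label{main:completion}
Let $R$ be a commutative Noetherian ring, $\ida\subsetneq R$ an ideal and $G\in\Db(R)$. Then
\[
\gtime(G\otimes_R R^\wedge_\ida)=\sup\{\gtime(G_\idm)\mid \idm\supseteq\ida\text{ maximal}\}\le\gtime(G).
\]
In particular, the Rouquier dimension of $\Db(R^\wedge_\ida)$ is at most that of $\Db(R)$.
\end{mainresult}

Letz \cite{Let21} proved that the number of steps needed to build a given complex over $R$ is unchanged by faithfully flat extension. The point of Theorem~\ref{main:completion} is that it also controls the complexes over the completion which do not come from $R$.

\subsection{The characterization results}

The \emph{embedding codimension} of a local ring $A$ is $\ecodim A=\edim A-\dim A$, where $\edim A$ is the minimal number of generators of the maximal ideal. This number alone decides the second question for local rings.

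\begin{mainresult}[see Theorem~\ref{thm:local}]\label{main:local}
Let $R$ be a commutative Noetherian local ring. Then $\Db(R)$ has a strong generator if and only if
\[
\ecodim \widehat R_\idP=\ecodim R_{\idP\cap R}\qquad\text{for every }\idP\in\Spec\widehat R.
\]
\end{mainresult}

There is no hypothesis on the characteristic or on the singular locus. It follows, for instance, that a normal local ring with a strong generator is analytically normal. The criterion extends to a class of non-local rings which contains the semilocal, the regular and the quasi-excellent rings of finite dimension (Theorem~\ref{thm:nonlocal}). For arbitrary non-local rings it is necessary but not sufficient, and we do not obtain a characterization for a single such ring. The first question, on the other hand, has a complete answer.

\begin{mainresult}[see Theorem~\ref{thm:converse}]\label{main:converse}
A separated Noetherian scheme $X$ is quasi-excellent of finite dimension if and only if $\Db(\coh Y)$ has a strong generator for every integral scheme $Y$ finite over $X$. If $X$ is a $\mathbb{Q}$-scheme, it suffices to consider integral closed subschemes $Y\subseteq X$.
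\end{mainresult}

Aoki's theorem is the `only if' part of Theorem~\ref{main:converse}, and we use it for complete local rings in the `if' part of Theorem~\ref{main:local}. The other two implications are independent of it.

\subsection{The structure of the article}

\begin{itemize}
\item Section~\ref{sec:prelim} fixes notation and attaches to a complex a single morphism which obstructs building it in a given number of steps. This material is essentially known.
\item Section~\ref{sec:completion} tests that morphism on Koszul objects and proves Theorem~\ref{main:completion}.
\item Section~\ref{sec:flat} determines the flat homomorphisms $R\to S$ for which $\Db(S)$ is generated by complexes extended from $R$. The embedding codimension enters here.
\item Section~\ref{sec:consequences} proves Theorems~\ref{main:local} and~\ref{main:converse} and illustrates them on a ring of Nagata.
\end{itemize}

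\section{Preliminaries on generation time}\label{sec:prelim}

\subsection{Derived categories}

All rings are commutative and Noetherian, and complexes are graded cohomologically. Inside the derived category $\D(R)$ of all modules, $\Dm(R)$ and $\Db(R)$ are the full subcategories of complexes whose cohomology is degreewise finitely generated and bounded above, respectively bounded. We write $\Hom$ for morphisms of degree zero. If $R\to S$ is flat, we put $M_S=M\otimes_RS$. We use three standard facts.

\begin{enumerate}[label=(D\arabic*)]
\item\label{D:hom} For $W\in\Dm(R)$ and $M\in\Db(R)$, the modules $\Hom(W,\Sigma^iM)$ are finitely generated, vanish for $i\ll0$, and commute with flat base change.
\item\label{D:loc} Localization $\Db(R)\to\Db(U^{-1}R)$ at a multiplicative set is essentially surjective. So is restriction of $\Db(\coh X)$ to an open subscheme of a Noetherian scheme $X$.
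\item\label{D:primes} The modules $R/\idp$, $\idp\in\Spec R$, generate $\Db(R)$ as a thick subcategory.
\end{enumerate}

\subsection{Bounded generation and ghosts}

Let $\thick^0(G)$ consist of the summands of finite direct sums of shifts of $G$. For $n\ge1$, let $\thick^n(G)$ consist of the summands of those $C$ which fit in a triangle $E\to C\to N\to\Sigma E$ with $E\in\thick^0(G)$ and $N\in\thick^{n-1}(G)$. The union of these classes is the thick subcategory $\thick(G)$ generated by $G$.

\begin{definition}
The \emph{generation time} $\gtime(G)$ of $G\in\Db(R)$ is the least $n$ with $\thick^n(G)=\Db(R)$, or $\infty$ if there is none. We call $G$ a \emph{strong generator} if $\gtime(G)<\infty$. The \emph{Rouquier dimension} of $\Db(R)$ is the infimum of all generation times.
\end{definition}

If $\thick(G)$ contains a strong generator, then $G$ is itself one. A morphism $f$ is a \emph{$G$-ghost} if $\Hom(\Sigma^iG,f)=0$ for all $i$, and a \emph{$G$-coghost} if $\Hom(f,\Sigma^iG)=0$ for all $i$.

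\begin{lemma}[{\cite[Proposition~3.3]{Chr98} and its dual}]\label{lem:ghost}
Let $N\in\thick^n(G)$. If $f$ is a composite of $n+1$ $G$-ghosts, then $\Hom(N,f)=0$. If $f$ is a composite of $n+1$ $G$-coghosts, then $\Hom(f,N)=0$.
\end{lemma}

\begin{lemma}[{\cite[\S8]{Chr98}, \cite[\S2]{KK06}}]\label{lem:regular}
We have $\Db(R)=\thick^n(R)$ if and only if $R$ has global dimension at most $n$, that is, $R$ is regular and $\dim R\le n$.
\end{lemma}

\subsection{Obstruction morphisms}

The next construction underlies the converse coghost lemma of \cite{OS12}. We include proofs, because we need the lemma in a form which keeps track of annihilators.

\begin{construction}\label{constr:tower}
Let $G,M\in\Db(R)$ and put $W_0=M$. Given $W_j\in\Dm(R)$, choose for each $i$ finitely many generators of $\Hom(W_j,\Sigma^iG)$, say $b_i$ of them, with $b_i=0$ for $i\ll0$. This is possible by \ref{D:hom}. Only finitely many summands of
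\[
E_j=\bigoplus_i(\Sigma^iG)^{b_i}
\]
have cohomology in any given degree. Hence $E_j$ lies in $\Dm(R)$ and is also the product of these summands. The chosen generators therefore define a morphism $W_j\to E_j$, which we complete to a triangle
\[
W_{j+1}\xrightarrow{\phi_j}W_j\longrightarrow E_j\longrightarrow\Sigma W_{j+1}.
\]
Every morphism $W_j\to\Sigma^iG$ factors through $E_j$, so $\phi_j$ is a $G$-coghost. We call
\[
\phi=\phi_0\phi_1\cdots\phi_n\colon W_{n+1}\longrightarrow M
\]
an \emph{$n$-th obstruction} of $M$ relative to $G$. If $R\to S$ is flat, then $\phi_S$ is an $n$-th obstruction of $M_S$ relative to $G_S$, again by \ref{D:hom}.
\end{construction}

\begin{proposition}\label{prop:obstruction}
Let $\phi$ be an $n$-th obstruction of $M$ relative to $G$.
\begin{enumerate}[label=(\alph*)]
\item\label{ob:kill} If $u\colon M\to N$ is a morphism with $N\in\thick^n(G)$, then $u\phi=0$.
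\item\label{ob:factor} If $r\in R$ and $r\phi=0$, then $r\cdot\mathrm{id}_M$ factors through an object of $\thick^n(G)$.
\end{enumerate}
In particular, $M\in\thick^n(G)$ if and only if $\phi=0$.
\end{proposition}

\begin{proof}
Part \ref{ob:kill} follows from Lemma~\ref{lem:ghost}.

For \ref{ob:factor}, call a morphism $C\to C'$ an \emph{$s$-equivalence} if it induces isomorphisms on $H^i$ for all $i\ge-s$. Its fibre then has no cohomology in degrees $>-s$. So every morphism from $C$ to a complex with cohomology in degrees $>-s$ factors through $C'$.

Put $C_j=\cone(\phi_0\cdots\phi_j)$. We claim that for each $s$ there is an $s$-equivalence $C_j\to C'$ with $C'\in\thick^j(G)$. Each $E_j$ has an $s$-equivalence to an object of $\thick^0(G)$, namely the projection onto a large finite subsum. This settles the case $C_0\cong E_0$. For $j>0$, the octahedral axiom gives a triangle
\[
A\longrightarrow E_j\longrightarrow C_j\longrightarrow\Sigma A,\qquad A=\Sigma^{-1}C_{j-1}.
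\]
Choose an $s$-equivalence $E_j\to E'$ with $E'\in\thick^0(G)$, and then $s'\ge s$ such that $E'$ has cohomology in degrees $>-s'$. By induction there is an $s'$-equivalence $A\to A'$ with $A'\in\thick^{j-1}(G)$. The composite $A\to E_j\to E'$ factors through a morphism $A'\to E'$, whose cone $C'$ lies in $\thick^j(G)$. Complete the resulting square to a morphism of triangles. Its component $C_j\to C'$ is an $s$-equivalence by the five lemma, which proves the claim.

If $r\phi=0$, then $r\cdot\mathrm{id}_M$ factors as $M\to C_n\to M$. As $M$ is bounded, the claim shows that $C_n\to M$ factors through an object of $\thick^n(G)$. For the last assertion, take $u=\mathrm{id}_M$ and $r=1$.
\end{proof}

We record two consequences due to Letz \cite{Let21}.

\begin{corollary}\label{cor:letz}
Let $G,M\in\Db(R)$.
\begin{enumerate}[label=(\alph*)]
\item\label{letz:flat} If $R\to S$ is faithfully flat, then $M\in\thick^n(G)$ if and only if $M_S\in\thick^n(G_S)$. In particular, $\gtime(G)\le\gtime(G_S)$.
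\item\label{letz:local} Localization does not increase generation time, and $\gtime(G)=\sup_\idm\gtime(G_\idm)$, where $\idm$ runs over the maximal ideals.
\end{enumerate}
\end{corollary}

\begin{proof}
By \ref{D:hom}, the vanishing of an obstruction $\phi\in\Hom(W_{n+1},M)$ can be checked after a faithfully flat extension, or after localizing at all maximal ideals. Now apply Proposition~\ref{prop:obstruction} and \ref{D:loc}.
\end{proof}

\section{Generation time and completion}\label{sec:completion}

In this section $G$ is a fixed object of $\Db(R)$. We carry out the strategy of \cite{MS25} described in the introduction.

\subsection{Koszul objects}

For $x\in R$ and $M\in\Db(R)$, the Koszul object $M\kos x$ is the cone of $x\colon M\to M$.

\begin{lemma}\label{lem:koszul}
Let $x$ lie in the Jacobson radical of $R$. If $M\kos x^m\in\thick^n(G)$ for all $m\ge1$, then $M\in\thick^n(G)$.
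\end{lemma}

\begin{proof}
Let $\phi\colon W\to M$ be an $n$-th obstruction relative to $G$. In the exact sequence
\[
\Hom(W,M)\xrightarrow{x^m}\Hom(W,M)\longrightarrow\Hom(W,M\kos x^m),
\]
the second map kills $\phi$ by Proposition~\ref{prop:obstruction}\ref{ob:kill}. Hence $\phi\in\bigcap_mx^m\Hom(W,M)$. The module $\Hom(W,M)$ is finitely generated, so $\phi=0$ by Krull's intersection theorem. Thus $M\in\thick^n(G)$.
\end{proof}

\begin{proposition}\label{prop:finite-length}
Let $R$ be local. If $\thick^n(G)$ contains every object of $\Db(R)$ with cohomology of finite length, then $\gtime(G)\le n$.
\end{proposition}

\begin{proof}
Let $x_1,\dots,x_e$ generate the maximal ideal, and let $\mathsf{C}_j\subseteq\Db(R)$ consist of the complexes whose cohomology is supported on $V(x_1,\dots,x_j)$. By assumption $\mathsf{C}_e\subseteq\thick^n(G)$. If $M\in\mathsf{C}_{j-1}$, then $M\kos x_j^m\in\mathsf{C}_j$ for all $m\ge 1$. By Lemma~\ref{lem:koszul}, the inclusion $\mathsf{C}_j\subseteq\thick^n(G)$ therefore implies $\mathsf{C}_{j-1}\subseteq\thick^n(G)$. Descending induction reaches $\mathsf{C}_0=\Db(R)$.
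\end{proof}

\subsection{Passing to the completion}

\begin{theorem}\label{thm:completion}
If $R$ is local, then $\gtime(G_{\widehat R})=\gtime(G)$.
\end{theorem}

\begin{proof}
The inequality $\ge$ is Corollary~\ref{cor:letz}\ref{letz:flat}. Suppose that $\gtime(G)=n<\infty$, and let $N\in\Db(\widehat R)$ have cohomology of finite length. Viewed over $R$, the complex $N$ lies in $\Db(R)=\thick^n(G)$, and the multiplication map $N\otimes_R\widehat R\to N$ is a quasi-isomorphism. Hence $N\in\thick^n(G_{\widehat R})$. Proposition~\ref{prop:finite-length}, applied to $\widehat R$, gives $\gtime(G_{\widehat R})\le n$.
\end{proof}

\begin{corollary}\label{cor:adic}
Let $S=R^\wedge_\ida$ for a proper ideal $\ida$ of an arbitrary ring $R$. Then $\gtime(G_S)$ is the supremum of $\gtime(G_\idm)$ over the maximal ideals $\idm\supseteq\ida$. In particular, $\gtime(G_S)\le\gtime(G)$.
\end{corollary}

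\begin{proof}
The maximal ideals of $S$ are the ideals $\idm S$ for such $\idm$, and $R_\idm\to S_{\idm S}$ induces an isomorphism of completions. By Theorem~\ref{thm:completion}, the images of $G$ over these two local rings have the same generation time. We conclude by Corollary~\ref{cor:letz}\ref{letz:local}.
\end{proof}

\section{Thick generation along flat homomorphisms}\label{sec:flat}

By Theorem~\ref{thm:completion}, a strong generator over a local ring generates the bounded derived category of the completion. We now work out what this means for the rings, and do so for an arbitrary flat homomorphism. The maps which appear are flat counterparts of the exceptional complete intersections of Iyengar, Letz, Liu and Pollitz \cite{ILLP22}, who related surjections of that kind to thick subcategories.

\subsection{Dividing by one element}

Let $(T,\idt,\ell)$ be a local ring, $x\in\idt$ a non-zero-divisor and $H=T/xT$. There is an exact sequence of $H$-modules
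\begin{equation}\label{eq:chi}
0\longrightarrow\ell\xrightarrow{1\mapsto x}\idt/x\idt\longrightarrow H\longrightarrow\ell\longrightarrow0.
\end{equation}
Denote its class by $\chi\colon\ell\to\Sigma^2\ell$. As $x$ is a non-zero-divisor on $\idt$ and on $T$, the two middle terms form a complex representing $\ell\lot_TH$. We obtain a triangle in $\D(H)$,
\begin{equation}\label{eq:chi-triangle}
\Sigma\ell\longrightarrow\ell\lot_TH\longrightarrow\ell\xrightarrow{\pm\chi}\Sigma^2\ell.
\end{equation}
Both parts of the next lemma are classical; see \cite[\S27]{Nag62} and \cite{Avr98}.

\begin{lemma}\label{lem:chi}
In this situation:
\begin{enumerate}[label=(\alph*)]
\item\label{chi:split} if $x\notin\idt^2$, then $\ell$ is a summand of $\ell\lot_TH$ in $\D(H)$;
\item\label{chi:nonnil} if $T$ is regular and $x\in\idt^2$, then $\chi$ is not nilpotent in $\Ext^*_H(\ell,\ell)$.
\end{enumerate}
\end{lemma}

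\begin{proof}
\ref{chi:split} The composite $\ell\to\idt/x\idt\to\idt/\idt^2$ is an injection of vector spaces. So the first map of \eqref{eq:chi} splits and $\chi=0$.

\ref{chi:nonnil} The cone of $\chi$ is perfect over $H$ by \eqref{eq:chi-triangle}, and so is the cone of each power of $\chi$ by the octahedral axiom. If some power vanished, a shift of $\ell$ would be a summand of a perfect complex, and $H$ would be regular. But $\edim H=\dim T>\dim H$.
\end{proof}

\subsection{Factorizations of flat local homomorphisms}

We use Cohen factorizations \cite[Theorem~1.1]{AFH94}: a local homomorphism $A\to B$ with $B$ complete factors into local homomorphisms $A\to A'\to B$, where $A'$ is complete, $A\to A'$ is flat with regular closed fibre, and $A'\to B$ is surjective. The inequality in the following lemma goes back to Lech \cite{Lec64}.

\begin{lemma}\label{lem:factorization}
Let $(A,\idm,k)\to(B,\idn,\ell)$ be a flat local homomorphism with $B$ complete. It factors into local homomorphisms $A\to Q\to B$, where $Q$ is complete and $B=Q/I$, in such a way that:
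\begin{enumerate}[label=(\alph*)]
\item\label{fac:square} $I$ is contained in the square of the maximal ideal of $Q$;
\item\label{fac:thick} $\ell\in\thick(k\lot_AQ)$ in $\D(Q)$;
\item\label{fac:codim} $\ecodim A\le\ecodim B$, with equality if and only if $I=0$.
\end{enumerate}
If $I=0$, then $B/\idm B$ is a complete intersection.
\end{lemma}

\begin{proof}
Call a factorization $A\to Q\twoheadrightarrow B$ through a complete local ring \emph{admissible} if \ref{fac:thick} holds and $\ecodim Q=\ecodim A$.

A Cohen factorization $A\to A'\to B$ is admissible. Indeed, $k\lot_AA'$ is the regular local ring $P=A'/\idm A'$, over which $\ell$ has a finite free resolution, so \ref{fac:thick} holds. By flatness, $\dim A'=\dim A+\dim P$. Let $\mathbf{y}$ in $A'$ lift a regular system of parameters of $P$. Then $\mathbf{y}$ is part of a minimal generating set of the maximal ideal of $A'$. The ring $A'/(\mathbf{y})$ is flat over $A$ by \cite[Corollary to Theorem~22.5]{Mat86}, and $\idm$ generates its maximal ideal, so it has the same embedding dimension as $A$. Hence $\edim A'=\edim A+\dim P$.

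Consider any admissible factorization, with kernel $I$. The functor $-\lot_QB$ sends $k\lot_AQ$ to the module $B/\idm B$. By \ref{fac:thick}, the complex $\ell\lot_QB$ is therefore bounded, so $I$ has finite projective dimension over $Q$. Consequently, if $I\ne0$, then $I$ contains a non-zero-divisor \cite[Corollary~1.4.7]{BH93}.

If \ref{fac:square} fails, prime avoidance gives a non-zero-divisor $x\in I$ outside the square of the maximal ideal. Then $A\to Q/xQ\to B$ is again admissible. Indeed, dimension and embedding dimension both drop by one. Applying $-\lot_QQ/xQ$ to \ref{fac:thick} and using Lemma~\ref{lem:chi}\ref{chi:split}, we get \ref{fac:thick} for $Q/xQ$.

After finitely many such steps we reach an admissible factorization satisfying \ref{fac:square}, with $Q=A'/(x_1,\dots,x_s)$ for a regular sequence $x_1,\dots,x_s$. Now $\edim B=\edim Q$, so
\[
\ecodim B-\ecodim A=\dim Q-\dim B.
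\]
This is positive if $I\ne0$, since $I$ then contains a non-zero-divisor, and \ref{fac:codim} follows. If $I=0$, then $B/\idm B=P/(x_1,\dots,x_s)$ has dimension $\dim B-\dim A=\dim P-s$, so it is a complete intersection.
\end{proof}

\subsection{The criterion}

We first treat residue fields. The ghost used below is a degree two element of the homotopy Lie algebra of $B$, and detecting such elements on a hypersurface is a standard device; see \cite{Avr98}. No part of that theory is needed for the proof.

\begin{proposition}\label{prop:flat-local}
Let $(A,\idm,k)\to(B,\idn,\ell)$ be a flat local homomorphism. Then $\ecodim A\le\ecodim B$, and the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item\label{fl:codim} $\ecodim A=\ecodim B$;
\item\label{fl:fibre} $\ell\in\thick(B/\idm B)$ in $\Db(B)$;
\item\label{fl:some} $\ell\in\thick(G_B)$ for some $G\in\Db(A)$.
\end{enumerate}
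If they hold, then $B/\idm B$ is a complete intersection.
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:letz}\ref{letz:flat} we may assume that $B$ is complete. Choose $Q$ and $I$ as in Lemma~\ref{lem:factorization}. That lemma gives the inequality. It also shows that \ref{fl:codim} implies $Q=B$, and hence \ref{fl:fibre} and the last assertion. For \ref{fl:fibre}$\Rightarrow$\ref{fl:some}, take $G=k$.

Suppose that \ref{fl:codim} fails, so that $I\ne0$. We show that \ref{fl:some} fails. By Cohen's structure theorem, $Q=T/\idb$ for a regular local ring $(T,\idt,\ell)$ with $\idb\subseteq\idt^2$. Then $B=T/\idc$ with $\idb\subsetneq\idc\subseteq\idt^2$. By Nakayama's lemma there is an ideal $\idc'$ with
\[
\idb+\idt\idc\subseteq\idc'\subseteq\idc\qquad\text{and}\qquad\idc/\idc'\cong\ell.
\]
Pick $f\in\idc\setminus\idc'$. As $\idt\idc\subseteq\idc'$, we have an exact sequence of $B$-modules
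\begin{equation}\label{eq:zeta}
0\longrightarrow\ell\xrightarrow{1\mapsto f}\idt/\idc'\longrightarrow B\longrightarrow\ell\longrightarrow0.
\end{equation}
Let $\zeta\colon\ell\to\Sigma^2\ell$ be its class in $\D(B)$.

\emph{The morphism $\zeta$ is a $G_B$-ghost for every $G\in\Db(A)$.} Up to sign, $\zeta=\Sigma\alpha\circ\delta$, where $\delta\colon\ell\to\Sigma\idn$ and $\alpha\colon\idn\to\Sigma\ell$ are the classes of
\[
0\to\idn\xrightarrow{\iota}B\to\ell\to0\qquad\text{and}\qquad0\to\ell\to\idt/\idc'\to\idn\to0.
\]
Since $\idb\subseteq\idc'$, the sequence $0\to\ell\to T/\idc'\to B\to0$ consists of $Q$-modules, and the second sequence above is its pullback along $\iota$. So $\alpha$ factors through $\iota$ in $\D(Q)$. As $\Sigma\iota\circ\delta=0$, the morphism $\zeta$ restricts to zero in $\D(Q)$, and hence in $\D(A)$. The adjunction $\Hom_{\D(B)}(\Sigma^iG_B,-)\cong\Hom_{\D(A)}(\Sigma^iG,-)$ now shows that $\zeta$ is a ghost.

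\emph{The morphism $\zeta$ is not nilpotent.} Put $H=T/fT$. The canonical maps $\idt/f\idt\to\idt/\idc'$ and $H\to B$ give a morphism from \eqref{eq:chi}, with $x=f$, to \eqref{eq:zeta} which is the identity at both ends. Restriction along $H\to B$ therefore sends $\zeta$ to $\chi$. Since $0\ne f\in\idt^2$, Lemma~\ref{lem:chi}\ref{chi:nonnil} applies.

If $\ell$ belonged to $\thick^n(G_B)$, then Lemma~\ref{lem:ghost} would give $\zeta^{n+1}=0$. Hence \ref{fl:some} fails.
\end{proof}

\begin{definition}
A flat homomorphism $R\to S$ \emph{preserves embedding codimension} if $\ecodim S_\idq=\ecodim R_{\idq\cap R}$ for every $\idq\in\Spec S$.
\end{definition}

This holds if the fibres are regular, by condition \ref{fl:fibre} above. It also holds if $R$ and $S$ are both regular, whatever the fibres are.

\begin{theorem}\label{thm:dense}
A flat homomorphism $R\to S$ preserves embedding codimension if and only if the complexes $G_S$, $G\in\Db(R)$, generate $\Db(S)$ as a thick subcategory.
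\end{theorem}

\begin{proof}
Let $\mathsf{T}$ be the thick subcategory generated by these complexes. It is the union of the subcategories $\thick(G_S)$. If $\mathsf{T}=\Db(S)$, then each $S/\idq$ lies in one of them. Localizing at $\idq$, we obtain condition \ref{fl:some} of Proposition~\ref{prop:flat-local} for $R_{\idq\cap R}\to S_\idq$.

Conversely, suppose that embedding codimension is preserved and that $\mathsf{T}\ne\Db(S)$. By \ref{D:primes}, there is a prime $\idq$ which is maximal subject to $M=S/\idq\notin\mathsf{T}$. Put $\idp=\idq\cap R$ and $E=S/\idp S$, an object of $\mathsf{T}$. By Proposition~\ref{prop:flat-local}, $M_\idq\in\thick^n(E_\idq)$ for some $n$. An $n$-th obstruction $\phi$ of $M$ relative to $E$ thus vanishes at $\idq$, so $s\phi=0$ for some $s\in S\setminus\idq$.

By Proposition~\ref{prop:obstruction}\ref{ob:factor}, $s\cdot\mathrm{id}_M$ is zero in the Verdier quotient $\Db(S)/\mathsf{T}$. Its cone $S/(\idq+sS)$ has a finite filtration by modules $S/\idq'$ with $\idq'\supsetneq\idq$, and so lies in $\mathsf{T}$. Hence $s\cdot\mathrm{id}_M$ is also invertible in the quotient. It follows that $M\in\mathsf{T}$, a contradiction.
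\end{proof}

\begin{corollary}\label{cor:descent}
Let $R\to S$ be flat and preserve embedding codimension. If $\Db(S)$ has a strong generator, then it has one of the form $G_S$ with $G\in\Db(R)$. If $R\to S$ is faithfully flat, such a $G$ is a strong generator of $\Db(R)$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:dense}, a strong generator of $\Db(S)$ lies in $\thick(G_S)$ for some $G$. The second assertion is Corollary~\ref{cor:letz}\ref{letz:flat}.
\end{proof}

\section{Consequences for strong generation}\label{sec:consequences}

We use the definition of quasi-excellence in the following form; see \cite[Tags 07QT, 0381 and 07PC]{Stacks}. A ring $R$ is quasi-excellent if and only if, for every prime $\idp$ and every finite purely inseparable extension $L$ of the residue field $\kappa(\idp)$,
\begin{enumerate}[label=(E\arabic*)]
\item\label{E:fibres} the ring $\widehat{R_\idq}\otimes_RL$ is regular for each prime $\idq\supseteq\idp$, and
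\item\label{E:open} there is a finite $R$-subalgebra $S\subseteq L$ with fraction field $L$ such that $S_f$ is regular for some $f\ne0$.
\end{enumerate}
A scheme is quasi-excellent if it has an affine open cover by spectra of such rings. Complete local rings are quasi-excellent, and so are schemes of finite type over a quasi-excellent scheme.

\begin{theorem}[Aoki \cite{Aok21}]\label{thm:aoki}
If $X$ is a separated Noetherian quasi-excellent scheme of finite dimension, then $\Db(\coh X)$ has a strong generator.
\end{theorem}

\subsection{Characterization for local rings}

\begin{theorem}\label{thm:local}
The following are equivalent for a local ring $R$:
\begin{enumerate}[label=(\roman*)]
\item\label{loc:strong} $\Db(R)$ has a strong generator;
\item\label{loc:dense} the complexes $G_{\widehat R}$, $G\in\Db(R)$, generate $\Db(\widehat R)$ as a thick subcategory;
\item\label{loc:codim} $R\to\widehat R$ preserves embedding codimension.
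\end{enumerate}
\end{theorem}

\begin{proof}
The implication \ref{loc:strong}$\Rightarrow$\ref{loc:dense} follows from Theorem~\ref{thm:completion}, and \ref{loc:dense}$\Leftrightarrow$\ref{loc:codim} is Theorem~\ref{thm:dense}. The category $\Db(\widehat R)$ has a strong generator by Theorem~\ref{thm:aoki}, so Corollary~\ref{cor:descent} gives \ref{loc:codim}$\Rightarrow$\ref{loc:strong}.
\end{proof}

\begin{corollary}\label{cor:analytic}
Let $R$ be a local ring such that $\Db(R)$ has a strong generator. Then:
\begin{enumerate}[label=(\alph*)]
\item the singular locus of $\widehat R$ is the preimage of that of $R$;
\item the fibres of $R\to\widehat R$ are locally complete intersections;
\item if $R$ is reduced or normal, then so is $\widehat R$.
\end{enumerate}
\end{corollary}

\begin{proof}
A local ring is regular if and only if its embedding codimension is zero, which gives (a). Part (b) is the last assertion of Proposition~\ref{prop:flat-local}. Serre's conditions $(R_i)$ ascend to $\widehat R$ by (a), since contracting a prime to $R$ does not increase its height. The conditions $(S_i)$ ascend because the fibres are Cohen--Macaulay \cite[Theorem~23.9]{Mat86}. This proves (c).
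\end{proof}

\subsection{Beyond local rings}

Here we also use Gabber's lifting theorem \cite{KS21}: if a Noetherian ring $S$ is $\ida$-adically complete and $S/\ida$ is quasi-excellent, then $S$ is quasi-excellent.

\begin{theorem}\label{thm:nonlocal}
If $\Db(R)$ has a strong generator, then $R_\idm\to\widehat{R_\idm}$ preserves embedding codimension for every maximal ideal $\idm$. The converse holds if $\dim R<\infty$ and the maximal ideals at which $R$ is singular lie in a finite union of quasi-excellent locally closed subschemes of $\Spec R$.
\end{theorem}

Besides the rings named in the introduction, the hypothesis of the converse covers every algebra of finite type over a discrete valuation ring, excellent or not.

\begin{proof}
The first assertion follows from Corollary~\ref{cor:letz}\ref{letz:local} and Theorem~\ref{thm:local}. For the converse, the same two results show that each $\Db(R_\idm)$ has a strong generator, and then that $R_\idr\to\widehat{R_\idr}$ preserves embedding codimension for every prime $\idr$.

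We may assume that the given subschemes are $Z_i=\Spec(R_{f_i}/\ida_i)$ for $i=1,\dots,c$. Let $S_i$ be the $\ida_i$-adic completion of $R_{f_i}$. It is quasi-excellent by Gabber's theorem, and $\dim S_i\le\dim R$.

The flat map $R\to S_i$ preserves embedding codimension. Indeed, let $\idq$ be a prime of $S_i$ and $\idn\supseteq\idq$ a maximal ideal. The completion $T$ of $(S_i)_\idn$ equals $\widehat{R_\idr}$ for $\idr=\idn\cap R$. Choose a prime $\idP$ of $T$ over $\idq$. Proposition~\ref{prop:flat-local} gives
\[
\ecodim R_{\idq\cap R}\le\ecodim(S_i)_\idq\le\ecodim T_\idP=\ecodim R_{\idq\cap R}.
\]

By Theorem~\ref{thm:aoki} and Corollary~\ref{cor:descent}, there is $G_i\in\Db(R)$ such that $n_i=\gtime((G_i)_{S_i})$ is finite. Put $G=R\oplus G_1\oplus\dots\oplus G_c$. If a maximal ideal $\idm$ lies in $Z_i$, then $\gtime(G_\idm)\le n_i$ by Corollary~\ref{cor:adic}, applied to $R_{f_i}$. If it lies in no $Z_i$, then $R_\idm$ is regular and $\gtime(G_\idm)\le\dim R$ by Lemma~\ref{lem:regular}. Hence $\gtime(G)<\infty$ by Corollary~\ref{cor:letz}\ref{letz:local}.
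\end{proof}

\subsection{The converse to Aoki's theorem}

This part depends on Section~\ref{sec:completion} but not on Section~\ref{sec:flat}. The first two assertions of the next lemma are known (compare \cite{IT16,IT19}); the third is where completion enters.

\begin{lemma}\label{lem:domain}
Let $S$ be a domain with fraction field $L$, and suppose that $\Db(S)$ has a strong generator $G$. Then:
\begin{enumerate}[label=(\alph*)]
\item\label{dom:open} $S_f$ is regular for some $f\ne0$;
\item\label{dom:dim} $\dim S\le\gtime(G)+1$;
\item\label{dom:fibre} $\widehat{S_\idq}\otimes_SL$ is regular for every prime $\idq$ of $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $n=\gtime(G)$. Choose $f\ne0$ such that $G_f$ has free cohomology, so that $G_f\in\thick^0(S_f)$. Let $T$ be either $S_f$ or $\widehat{S_\idq}\otimes_SL$. Then $\gtime(G_T)\le n$ by Corollary~\ref{cor:letz}\ref{letz:local} and Theorem~\ref{thm:completion}. As $f$ is invertible in $T$, we also have $G_T\in\thick^0(T)$. Hence $\Db(T)=\thick^n(T)$, and $T$ is regular of dimension at most $n$ by Lemma~\ref{lem:regular}. This proves \ref{dom:open} and \ref{dom:fibre}.

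For \ref{dom:dim}, take a chain of primes $0=\idp_0\subsetneq\dots\subsetneq\idp_d$. Suppose that $1\le i<d$ and $f\notin\idp_{i-1}$. The local domain $(S/\idp_{i-1})_{\idp_{i+1}}$ has dimension at least two. It therefore has infinitely many primes of height one, and only finitely many of them contain $f$. So we can replace $\idp_i$ by a prime not containing $f$. Doing this for $i=1,\dots,d-1$ in turn, we get $d-1\le\dim S_f\le n$.
\end{proof}

\begin{theorem}\label{thm:converse}
The following are equivalent for a separated Noetherian scheme $X$:
\begin{enumerate}[label=(\roman*)]
\item\label{con:qe} $X$ is quasi-excellent and of finite dimension;
\item\label{con:finite} $\Db(\coh Y)$ has a strong generator for every integral scheme $Y$ finite over $X$.
\end{enumerate}
If $X$ is a $\mathbb{Q}$-scheme, they are also equivalent to:
\begin{enumerate}[label=(\roman*),resume]
\item\label{con:closed} $\Db(\coh Y)$ has a strong generator for every integral closed subscheme $Y\subseteq X$.
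\end{enumerate}
\end{theorem}

\begin{proof}
Theorem~\ref{thm:aoki} gives \ref{con:qe}$\Rightarrow$\ref{con:finite}, and \ref{con:finite}$\Rightarrow$\ref{con:closed} is clear.

Assume \ref{con:finite}. Let $\Spec R\subseteq X$ be an affine open, $\idp$ a prime of $R$, and $L$ a finite purely inseparable extension of $\kappa(\idp)$. Choose a finite $R$-subalgebra $S\subseteq L$ with fraction field $L$, taking $S=R/\idp$ if $L=\kappa(\idp)$. The morphism $\Spec S\to X$ is separated and quasi-finite. By Zariski's main theorem, $\Spec S$ is open in a scheme $Y$ finite over $X$. Replacing $Y$ by the reduced closure of $\Spec S$, we may assume that $Y$ is integral. So $\Db(S)$ has a strong generator by \ref{con:finite} and \ref{D:loc}.

Lemma~\ref{lem:domain}\ref{dom:open} now gives \ref{E:open}. Since $S$ is finite over $R$, for each prime $\idq\supseteq\idp$ we have
\[
\widehat{R_\idq}\otimes_RL\cong(\widehat{R_\idq}\otimes_RS)\otimes_SL\cong\prod_{\idq'}\widehat{S_{\idq'}}\otimes_SL,
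\]
where $\idq'$ runs over the finitely many primes of $S$ above $\idq$. Thus Lemma~\ref{lem:domain}\ref{dom:fibre} gives \ref{E:fibres}, and $R$ is quasi-excellent. Applying Lemma~\ref{lem:domain}\ref{dom:dim} to $R/\idp$ for the finitely many minimal primes $\idp$, we get $\dim R<\infty$. As $X$ has a finite affine cover, \ref{con:qe} follows.

If $X$ is a $\mathbb{Q}$-scheme, then always $L=\kappa(\idp)$ and $S=R/\idp$. We may then take for $Y$ the reduced closure of $\Spec S$ in $X$, so the argument only needs \ref{con:closed}.
\end{proof}

\begin{remark}
Condition \ref{con:closed} is too weak in positive characteristic, as every discrete valuation ring satisfies it, including the non-excellent ones. Likewise, the converse in Theorem~\ref{thm:nonlocal} needs some global hypothesis. Hochster \cite{Hoc73} constructed a one-dimensional domain with infinitely many maximal ideals whose localizations at these ideals are all excellent and singular. Their completion maps preserve embedding codimension, but there is no strong generator by Lemma~\ref{lem:domain}\ref{dom:open}.
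\end{remark}

\subsection{Case study: a ring of Nagata}

Let $k$ be a field of characteristic zero. Nagata \cite[Appendix, Example~7]{Nag62} constructed a regular local ring $Q$ with completion $k[[x,u]]$, together with a prime element $f\in Q$ which equals $u^2$ in $\widehat Q$. The category $\Db(Q)$ has a strong generator, although $Q$ is not quasi-excellent.

Each ring $R$ below is one-dimensional, and $\widehat R$ has a unique minimal prime $\idP$. We put $\idp=\idP\cap R$. The condition of Theorem~\ref{thm:local} is automatic at the maximal ideal, so it only has to be checked at $\idP$.

\begin{example}
Let $R=Q/(f)$. Then $R_\idp$ is a field, while $\widehat R_\idP=k((x))[u]/(u^2)$ has embedding codimension one. So $\Db(R)$ has no strong generator, although it equals $\thick(R\oplus k)$ by \ref{D:primes}.
\end{example}

\begin{example}
Let $R=Q/(f^2)$. Both $R_\idp=Q_{(f)}/(f^2)$ and $\widehat R_\idP=k((x))[u]/(u^4)$ have embedding codimension one. So $\Db(R)$ has a strong generator, although $R$ is neither regular nor quasi-excellent. Together with the previous example, this shows that strong generation need not pass from a ring to its reduction.
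\end{example}

\begin{example}
Let $R=(Q/(f))[\varepsilon]/(\varepsilon^2)$. Every prime of $R$ and of $\widehat R$ is singular, so the singular loci correspond under completion. However, $\ecodim R_\idp=1$ and $\ecodim\widehat R_\idP=2$, and $\Db(R)$ has no strong generator. Thus the criterion of Theorem~\ref{thm:local} cannot be weakened to a comparison of singular loci.
\end{example}

\begin{thebibliography}{BHST16}

\bibitem[AT15]{AT15} T. Aihara and R. Takahashi, \emph{Generators and dimensions of derived categories of modules}, Comm. Algebra 43 (2015), 5003--5029.

\bibitem[Aok21]{Aok21} K. Aoki, \emph{Quasiexcellence implies strong generation}, J. Reine Angew. Math. 780 (2021), 133--138.

\bibitem[Avr98]{Avr98} L. L. Avramov, \emph{Infinite free resolutions}, in: Six lectures on commutative algebra, Progr. Math. 166, Birkh\"auser, 1998, 1--118.

\bibitem[AFH94]{AFH94} L. L. Avramov, H.-B. Foxby and B. Herzog, \emph{Structure of local homomorphisms}, J. Algebra 164 (1994), 124--145.

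\bibitem[BHST16]{BHST16} A. Bahlekeh, E. Hakimian, S. Salarian and R. Takahashi, \emph{Annihilation of cohomology, generation of modules and finiteness of derived dimension}, Q. J. Math. 67 (2016), 387--404.

\bibitem[BV03]{BV03} A. Bondal and M. Van den Bergh, \emph{Generators and representability of functors in commutative and noncommutative geometry}, Mosc. Math. J. 3 (2003), 1--36.

\bibitem[BH93]{BH93} W. Bruns and J. Herzog, \emph{Cohen--Macaulay rings}, Cambridge University Press, 1993.

\bibitem[Chr98]{Chr98} J. D. Christensen, \emph{Ideals in triangulated categories: phantoms, ghosts and skeleta}, Adv. Math. 136 (1998), 284--339.

\bibitem[DT15]{DT15} H. Dao and R. Takahashi, \emph{The dimension of a subcategory of modules}, Forum Math. Sigma 3 (2015), e19.

\bibitem[DLT25]{DLT25} S. Dey, P. Lank and R. Takahashi, \emph{Strong generation for module categories}, J. Pure Appl. Algebra 229 (2025).

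\bibitem[Hoc73]{Hoc73} M. Hochster, \emph{Non-openness of loci in Noetherian rings}, Duke Math. J. 40 (1973), 215--219.

\bibitem[ILLP22]{ILLP22} S. B. Iyengar, J. C. Letz, J. Liu and J. Pollitz, \emph{Exceptional complete intersection maps of local rings}, Pacific J. Math. 318 (2022), 275--293.

\bibitem[IT16]{IT16} S. B. Iyengar and R. Takahashi, \emph{Annihilation of cohomology and strong generation of module categories}, Int. Math. Res. Not. (2016), no.~2, 499--535.

\bibitem[IT19]{IT19} S. B. Iyengar and R. Takahashi, \emph{Openness of the regular locus and generators for module categories}, Acta Math. Vietnam. 44 (2019), 207--212.

\bibitem[KK06]{KK06} H. Krause and D. Kussin, \emph{Rouquier's theorem on representation dimension}, Contemp. Math. 406 (2006), 95--103.

\bibitem[KS21]{KS21} K. Kurano and K. Shimomoto, \emph{Ideal-adic completion of quasi-excellent rings (after Gabber)}, Kyoto J. Math. 61 (2021), 707--722.

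\bibitem[Lec64]{Lec64} C. Lech, \emph{Inequalities related to certain couples of local rings}, Acta Math. 112 (1964), 69--89.

\bibitem[Let21]{Let21} J. C. Letz, \emph{Local to global principles for generation time over commutative noetherian rings}, Homology Homotopy Appl. 23 (2021), no.~2, 165--182.

\bibitem[M\v{S}25]{MS25} J. Maillard and J. Šťovíček, \emph{Torsion and complete dualizable objects in tensor-triangulated categories over a Noetherian ring}, arXiv preprint, December 2025.

\bibitem[Mat86]{Mat86} H. Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.

\bibitem[Nag62]{Nag62} M. Nagata, \emph{Local rings}, Interscience, 1962.

\bibitem[Nee21]{Nee21} A. Neeman, \emph{Strong generators in $\mathbf{D}^{\mathrm{perf}}(X)$ and $\mathbf{D}^b_{\mathrm{coh}}(X)$}, Ann. of Math. (2) 193 (2021), 689--732.

\bibitem[O\v{S}12]{OS12} S. Oppermann and J. Šťovíček, \emph{Generating the bounded derived category and perfect ghosts}, Bull. Lond. Math. Soc. 44 (2012), 285--298.

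\bibitem[Rou08]{Rou08} R. Rouquier, \emph{Dimensions of triangulated categories}, J. K-Theory 1 (2008), 193--256.

\bibitem[Stacks]{Stacks} The Stacks Project Authors, \emph{The Stacks Project}, \url{https://stacks.math.columbia.edu}.

\end{thebibliography}

\end{document}
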